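\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,a4wide}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\wX}{\widetilde X}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\meas}{meas}
\let\leq\leqslant
\let\geq\geqslant

\begin{document}
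\title[Zeros of pseudo-Abelian integrals]{Uniform bounds for the zeros of pseudo-Abelian integrals in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the number of zeros of the integral of a rational form over the compact level hypersurfaces of a function $e^R\prod|P_i|^{\lambda_i}$ on $\RR^n$ in terms of $n$, the number of factors and the degrees. The real exponents $\lambda_i$ are arbitrary and no genericity is assumed. A uniform monotonicity theorem for volumes follows. The classical facts that we use are collected in an appendix.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $H$ be a real polynomial in two variables and let $\omega$ be a polynomial $1$-form. The integral of $\omega$ over a continuous family of ovals of the curves $H=h$ is an analytic function of $h$, called an \emph{Abelian integral}. Its zeros govern the limit cycles created by the perturbation $\rd H+\varepsilon\omega=0$. Varchenko \cite{Var} and Khovanskii \cite{Kho} proved that the number of isolated zeros is bounded in terms of the degrees of $H$ and $\omega$. An explicit bound was found in \cite{BNY}, and a polynomial one in the recent preprint \cite{DLS}.

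If $H$ is replaced with a Darboux function $e^R\prod|P_i|^{\lambda_i}$, one speaks of \emph{pseudo-Abelian integrals}. The level curves are now transcendental, and no Picard--Fuchs equation is available. The existence of a bound depending only on the degrees is part of Arnold's infinitesimal version of Hilbert's sixteenth problem; see \cite[Conj.~1 and 2]{Nov}. Novikov \cite{Nov} and Bobie\'nski and Marde\v si\'c \cite{BM} obtained locally uniform bounds near generic systems, and several degenerations were then treated one at a time \cite{BMN1,BMN2,Bra}. A recent preprint \cite{OAI} asserts that the number of limit cycles of a planar polynomial vector field is bounded in terms of its degree. By the Poincar\'e--Pontryagin criterion, this implies a uniform bound for the number of sign changes of $\int\omega$ in the plane.

The question makes sense in $n$ variables, where it concerns, for instance, the volume of the sets $\{H\leq h\}$. For $n\geq3$ it has no interpretation in terms of planar limit cycles. These sets form a family definable in the real exponential field, the exponents being among the parameters, so a uniform bound would follow if their volumes were definable in some o-minimal structure. For integrals of functions definable with the exponential this is a well-known open problem (see the introduction of \cite{CCRS}). The published results closest to ours fix the exponents and impose an arithmetic condition on them. Soufflet \cite{Sou2} proves non-oscillation for almost all exponents, and Kaiser \cite{Kai} proves definability in $\RR_{\mathrm{an},\exp}$ for algebraic ones. Integration of functions involving arbitrary real powers does lead outside $\RR_{\mathrm{an},\exp}$ \cite{Sou1}.

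In this article we prove the uniform bound in every dimension and for all real exponents, zeros being counted with multiplicity (Theorem~\ref{th:main}). In particular, for the rational function $\prod P_i^{\lambda_i}$ with integers $\lambda_i$, the bound does not depend on these integers. We deduce that the distribution function of a product of real powers of semialgebraic functions, for a signed semialgebraic density, has a bounded number of intervals of monotonicity (Corollary~\ref{cor:volumes}). The proof does not use \cite{OAI}, so for $n=2$ it gives an independent proof of \cite[Conj.~2]{Nov}. The bound is not effective, and non-real exponents are not covered.

\subsubsection*{Outline of the article}
Section~\ref{sec:statement} contains the statements and reduces them to generic systems. The difficulty is that a sequence of such systems may degenerate, with integer combinations of the exponents tending to zero at different rates. Section~\ref{sec:transport} shows that a cycle can be carried along a horizontal line of the $\log H$-plane while the arguments of the $P_i$ stay uniformly bounded. The estimate adapts the talweg method of D'Acunto and Kurdyka \cite{DK}.

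In Section~\ref{sec:split} we pass to an ultraproduct and look at the integral at a given scale. After applying difference operators whose steps are negligible at that scale, it becomes the sum of a function without singularities and of a function definable in $\RR_{\mathrm{an},\exp}$ (Theorem~\ref{th:split}). That such an operator can remove the slow part of a cycle was observed in \cite{BMN2} for a planar slow-fast system. Our construction combines the regularization of twisted cycles (see \cite{AK}) with iterated fibrations in curves, in the spirit of Artin's good neighbourhoods and of the complex cells of \cite{BN}.

Section~\ref{sec:doubling} derives doubling estimates, by descending induction on the scale (Theorem~\ref{th:tame}). The zeros are counted in Section~\ref{sec:count} by Petrov's method \cite{Pet}, in the form given to it in \cite{Nov,BM}.

\section{The main theorem and a first reduction}\label{sec:statement}

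\subsection{Setting and statement}
Throughout, \emph{subanalytic} means globally subanalytic, and \emph{definable} means definable in $\RR_{\mathrm{an},\exp}$. Fix $n,N\geq1$ and consider on $\RR^n$ a function
\[
t=R+\sum_{i=1}^k\lambda_i\log|P_i|,\qquad k\leq N,\quad\lambda_i\in\RR,
\]
where $R$ is a real rational function and the $P_i$ are real polynomials. Let $\Omega$ be a real rational $n$-form. We assume that the $P_i$, and the numerators and denominators of $R$ and $\Omega$, have degree at most $N$.

Let $J$ be an open interval. Let $U\subset\RR^n$ be an open set on which neither the $P_i$ nor the denominators vanish, and such that $t\colon U\to J$ is a proper submersion. Its fibres are compact oriented hypersurfaces. A \emph{family of cycles} $\gamma(z)$, $z\in J$, is an integer combination of such families of fibres.

\begin{thm}\label{th:main}
There is a number $B(n,N)$ such that the function
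\[
I(z)=\int_{\gamma(z)}\Omega/\rd t
\]
either vanishes identically or has at most $B(n,N)$ zeros in $J$, counted with multiplicity.
\end{thm}

By Rolle's theorem the same holds for $\int_{\gamma(z)}\omega$, with $\omega$ a rational $(n-1)$-form, since its derivative is $\int_{\gamma(z)}\rd\omega/\rd t$. We first draw the consequence for volumes.

\begin{cor}\label{cor:volumes}
Let $f_0,\dots,f_k,g$ be real functions on $A\subset\RR^n$, with $k\leq N$, whose joint graph is a semialgebraic set described by at most $N$ polynomials of degree at most $N$. Assume that $f_1,\dots,f_k$ are positive and that $g$ is integrable. For $\lambda\in\RR^k$, set $t=f_0+\sum\lambda_i\log f_i$. Then $\RR$ is the union of at most $B'(n,N)$ intervals on each of which
\[
M(z)=\int_{\{t\leq z\}}g\,\rd x
\]
is monotone.
\end{cor}

\begin{proof}
It is enough to bound the length of a sequence $z_0<z_1<\cdots$ along which the increments of $M$ are non-zero and alternate in sign. Since $M$ is right continuous, we may assume that the sets $\{t=z_j\}$ have measure zero. Alternation then survives each of the following approximations.

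First shrink $A$ so that $x$, $g$, the $f_i$ and $1/f_1,\dots,1/f_k$ are bounded. Next, for $\delta$ small, replace $A$ with
\[
A'=\{(x,y)\mid x\in A,\ |y_i-f_i(x)|<\delta\ (0\leq i\leq k),\ |y_{k+1}-g(x)|<\delta\},
\]
$t$ with $t'=y_0+\sum\lambda_i\log y_i$, and $g\,\rd x$ with $\Omega=(2\delta)^{-k-2}y_{k+1}\,\rd x\wedge\rd y$. Finally, let $Q\neq0$ be a polynomial of bounded degree vanishing on $\partial A'$, and replace $t'$ with $t''=t'+\varepsilon\log|Q|$, with $\varepsilon>0$ small.

The function $t''$ is proper on the open set $A'\cap\{Q\neq0\}$. Its critical locus is semialgebraic of bounded complexity, so it has boundedly many critical values. Between these, Theorem~\ref{th:main} applies to the derivative of the new function $M$.
\end{proof}

\subsection{Generic systems}\label{subsec:generic}
A \emph{generic system} consists of real $P_1,\dots,P_k$, $\lambda$ and $\Omega$ such that:
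\begin{itemize}
\item $P_1,\dots,P_n$ have degree one, and the hypersurfaces $P_i=0$ form, with the hyperplane at infinity, a simple normal crossing divisor $D\subset\PP^n$;
\item the $\lambda_i$ are linearly independent over $\QQ$;
\item $\Omega$ is regular on $X=\PP^n\smallsetminus D$ and has logarithmic poles along $D$.
\end{itemize}
The $P_i$ embed $X$ as a closed subvariety of $(\CC^*)^k$. We set
\[
\wX=\{w\in\CC^k\mid e^w\in X\},\qquad\wX_m=\{w\in\wX\mid\max_i|\Im w_i|\leq m\},\qquad t(w)=\lambda\cdot w,
\]
and $L_z=\wX\cap t^{-1}(z)$. For $v\in\ZZ^k$, the translation $\tau_v$ by $2\pi iv$ preserves $\wX$ and adds $2\pi i\lambda\cdot v$ to $t$. We give $\wX$ the complete metric induced by $\CC^k$, and denote by $\rho$ the norm of $\rd t$ on $\wX$. The \emph{gradient lift} of a path in $\CC$ is its lift by tangent vectors of least norm. It multiplies speeds by $1/\rho$.

The forms $\rd w_i$ generate $\Omega^1_{\PP^n}(\log D)$, and all the residues of $\rd t$ are non-zero. Hence $\rho$ is bounded below outside a compact subset of $X$, and $\rd t$ has finitely many zeros in the affine variety $X$. Let $V\subset\RR$ consist of $0$ and of the values of $\Re t$ at these zeros. Its cardinality is bounded in terms of the degrees. A \emph{strip} is a connected component $\Sigma$ of $\{z\mid\Re z\notin V\}$. Gradient lifts trivialize $t$ above $\Sigma$. An $(n-1)$-cycle $\gamma$ in one of the fibres above $\Sigma$ therefore defines a holomorphic function $I_\gamma=\int_\gamma\Omega/\rd t$ on the whole of $\Sigma$.

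If $x_1\cdots x_l$ is a local equation of $D$, the vector field $x_j\partial_j/\rd t(x_j\partial_j)$ is bounded, and its components in $\CC^k$ are real up to $O(x_j)$. Using near each point an index for which $|x_j|$ is smallest, and a partition of unity, we get a bounded vector field $\xi_\infty$ outside a compact subset of $X$ with
\begin{equation}\label{eq:infty}
\rd t(\xi_\infty)=1,\qquad|\Im\xi_\infty|=O(e^{-c|\Re w|})\quad\text{for some }c>0.
\end{equation}
Here and in the next lemma, constants may depend on the system.

\begin{lemma}\label{lem:growth}
In an unbounded strip, $I_\gamma(z)$ has polynomial growth when $|\Re z|\to\infty$ and $\Im z$ stays bounded.
\end{lemma}

\begin{proof}
Apply the flow of $\pm\xi_\infty$ to a family of cycles above a distant vertical segment. We obtain a continuous family of cycles in the sets $L_z\cap\wX_m\cap\{|\Re w|\leq C|\Re z|\}$, for some $m$ and $C$. These sets form a definable family. By definable triviality, above each of finitely many cells, the class of $\gamma$ is a fixed combination of definable families of cycles. Their volumes are $O(|z|^{n-1})$ by the Cauchy--Crofton formula, and $\Omega/\rd t$ is bounded.
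\end{proof}

\begin{lemma}\label{lem:reduction}
Suppose that Theorem~\ref{th:main} fails for some $(n,N)$. Then there are generic systems, with $k$ and the degrees bounded, and functions
\[
f(z)=I_{\gamma_+}(z+i\varepsilon)+I_{\gamma_-}(z-i\varepsilon)
\]
on a strip $\Sigma$ which are real on $\Sigma\cap\RR$ and have arbitrarily many sign changes there. Here $\gamma_\pm$ is a cycle in $L_{x\pm i\varepsilon}\cap\wX_1$ for some $x\in\Sigma\cap\RR$.
\end{lemma}

\begin{proof}
Let $I\neq0$ have $M$ zeros, with multiplicity, in the interior of a compact interval. Squaring the $P_i$ and the denominators, we may assume that they are positive on the corresponding cycles. At a zero $x_0$ of order $m$, the function $\varepsilon^{-m}\Re I(x_0+\varepsilon(u+i))$ tends, as $\varepsilon\to0$, to a non-zero multiple of $\Re(u+i)^m$, which has $m$ simple real roots. So $I(x+i\varepsilon)+I(x-i\varepsilon)$ has at least $M$ sign changes for small $\varepsilon$, and the $P_i$ have small arguments on the displaced cycles. Both properties persist under small real perturbations of $t$ and $\Omega$ on a complex neighbourhood of the cycles.

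Replace $R$ with $\delta^{-1}\log(1+\delta R)$, for $\delta$ small. Add to the $P_i$, with exponent zero, the denominator of $\Omega$ and $n+1$ copies of the constant $1$, and write $\Omega=G\,\rd x/\prod P_i$. Now perturb all the $P_i$ and $\lambda_i$ generically, in such a way that $n$ of the constants become polynomials of degree one and the last becomes a polynomial of degree $\deg G+n$. The resulting system is generic. Since $\#V$ is bounded, some strip contains arbitrarily many sign changes as $M\to\infty$.
\end{proof}

\section{Horizontal transport of cycles}\label{sec:transport}

In this section, $C$ denotes constants which depend only on $n$, $k$ and the degrees of a generic system. In the coordinates $(e^{\Re w},\Im w)$, the set $\wX_\pi$, the function $\Im t$ and the form $\rd t$ are subanalytic, jointly with $\lambda$ and the coefficients of the $P_i$. The function $\Re t$ is only definable. All the subanalytic objects chosen below belong to fixed subanalytic families.

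\begin{lemma}\label{lem:heights}
There is a set $E\subset\RR$ with at most $C$ elements such that $\dist(\Im t,E)\leq C\rho$ on $\wX_\pi$. Consequently $\dist(\Im t,E_m)\leq C\rho$ on $\wX_m$, where
\[
E_m=E+\{2\pi\lambda\cdot v\mid v\in\ZZ^k,\ \max|v_i|\leq m\}.
\]
\end{lemma}

\begin{proof}
Except for boundedly many $y$, the infimum of $\rho$ on $\wX_\pi\cap\{\Im t=y\}$ is positive. Choose subanalytically a point $w(y)$ of this set at which $\rho$ is at most twice the infimum. By Lemma~\ref{lem:PB}, $|w'(y)|\leq C/\dist(y,E)$ for a suitable $E$. It remains to note that $1=\Im\rd t(w')\leq\rho\,|w'|$.
\end{proof}

Let $\psi(w)$ be the infimum of $|\Im\xi|$ over the tangent vectors $\xi$ at $w$ with $\rd t(\xi)=1$. This function is upper semicontinuous and invariant under the $\tau_v$, and $\psi\leq1/\rho$.

\begin{lemma}\label{lem:talweg}
Let $J$ be a closed interval of length at most $h$, and let $\psi_J(x)$ be the supremum of $\psi$ on $\wX_\pi\cap t^{-1}(x+iJ)$, or $0$ if this set is empty. Then $\int_\RR\min(\psi_J,1/h)\,\rd x\leq C$.
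\end{lemma}

\begin{proof}
By monotone convergence we may restrict to $\max|\Re w_i|\leq A$, with $A$ as an additional parameter. Consider the compact subanalytic set $G$ of pairs $(w,s)$ with $w\in\wX_\pi$, $\Im t\in J$ and $0\leq s\leq\min(\psi(w),1/h)$.

Along a subanalytic curve in $G$, taking $\xi=w'/t'$ gives $\psi\leq|\Im w'|/|t'|+|w'|\,|\Im t'|/|t'|^2$. Since $\min(a,1/h)\leq\sqrt{a/h}$, we get
\[
s\,|t'|\leq|\Im w'|+\bigl(|w'|\,|\Im t'|/h\bigr)^{1/2}.
\]
The integral of the first term is bounded, because $\Im w$ is bounded and its coordinates are piecewise monotone. For the second, take $y=\Im t$ as parameter. Lemma~\ref{lem:PB} bounds the integral by $C\int_J(h\dist(y,E'))^{-1/2}\rd y$, with $\#E'\leq C$. Hence $\int s\,|\rd t|\leq C$ along the curve.

Decompose $G$ into boundedly many smooth subanalytic cells, on each of which $\rd\Re t$, $\rd s$ and $\rd\Re t\wedge\rd s$ vanish either identically or nowhere. For all but finitely many $x$, the maximum of $s$ on $G\cap\{\Re t=x\}$ is attained on a cell where $\rd\Re t\neq0$ and $\rd\Re t\wedge\rd s=0$. If $s$ is constant on such a cell, joining any two of its points by a subanalytic path shows that $s$ times the oscillation of $\Re t$ is at most $C$. Otherwise, $\Re t$ is constant on each connected component of each level of $s$. Choosing one point in each component gives a subanalytic curve with the same image under $(\Re t,s)$ as the cell. In both cases the cell contributes at most $C$.
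\end{proof}

\begin{prop}\label{prop:transport}
Let $m\geq2$ and let $S\subset\CC$ be a compact horizontal segment such that $t$ has no critical point on $Y=\wX_m\cap t^{-1}(S)$. There is a bounded vector field $\xi$ near $Y$, with $\rd t(\xi)=1$, such that $\Im w$ varies by at most $C\log m$ along any trajectory contained in $Y$.
\end{prop}

\begin{proof}
Let $c$ be the height of $S$. We first show that the non-zero numbers $|c-e|$, $e\in E_m$, are covered by at most $C\log m$ intervals $[\delta_j,2\delta_j]$. For each element of $E$, these numbers are the absolute values of a linear form at vectors of $\ZZ^{k+1}$ with entries at most $m$. Any $k+2$ such vectors satisfy a non-trivial integer relation with coefficients at most $Cm^{k+1}$. Their values thus cannot have all successive ratios larger than $C'm^{k+1}$, and the assertion follows.

Order the $\delta_j$ increasingly, and add $\delta_0=0$ and a last term $\infty$. Let $\psi_Y(x)$ be the supremum of $\psi$ on $Y\cap\{\Re t=x\}$. With $C_1$ the constant of Lemma~\ref{lem:heights}, we have
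\[
\int\psi_Y\,\rd x=C_1\sum_j\int_{\delta_j}^{\delta_{j+1}}\meas\{\psi_Y>C_1/\sigma\}\,\frac{\rd\sigma}{\sigma^2}.
\]
Translate into $\wX_\pi$ a point of $Y$ where $\psi>C_1/\sigma$. Its height is then at distance less than $\sigma$ from $E$, hence at distance at most $2\delta_j$ if $\sigma\leq\delta_{j+1}$. By Lemma~\ref{lem:talweg} with $h=\delta_j/C_1$ (with $h\to0$ if $j=0$), each term of the sum is at most $C$. So $\int\psi_Y\leq C\log m$.

The function $\psi_Y$ is bounded and piecewise continuous. Choose a continuous $\Psi>\psi_Y$ with integral at most $C\log m$. The conditions $\rd t(\xi)=1$ and $|\Im\xi|<\Psi(\Re t)$ are convex. They can be met near each point of $Y$, and $\xi_\infty$ meets them outside a compact subset of $Y$, by \eqref{eq:infty}. A partition of unity yields $\xi$.
\end{proof}

\section{Local structure at a given scale}\label{sec:split}

\subsection{Setting, notation and statement}
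From now on we work with an ultraproduct of generic systems having the same $k$ and the same degrees (see \cite{Gol} for this language). Sets, functions and chains are internal, and chains have coefficients in ${}^*\CC$. The words \emph{finite} and \emph{finitely many} refer to standard bounds. An object is algebraic, subanalytic, definable or constructible (see the appendix) if it is a member, for a possibly non-standard parameter, of a standard family of that kind.

We write $a\lesssim b$ or $a=O(b)$ if $a/b$ is finite, $a\ll b$ or $a=o(b)$ if $a/b$ is infinitesimal, and $a\asymp b$ if $a\lesssim b\lesssim a$. A \emph{scale} is a class for $\asymp$. A finite-dimensional $\RR$-subspace of ${}^*\RR$ meets only finitely many scales. \emph{Saturation} is the following principle: if a countable intersection of internal sets lies in a countable union of internal sets, then finitely many sets suffice on each side.

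\subsubsection*{Narrow functions}
A chain is \emph{narrow} if it lies in $\wX_m$ for a standard $m$. It is \emph{short} if, moreover, it lies in finitely many balls of finite radius. A function on a strip $\Sigma$ is \emph{narrow at height $c$} if it is a finite sum
\begin{equation}\label{eq:narrow}
f(z)=\sum_jI_{\gamma_j}(z+ia_j),\qquad a_j\in{}^*\RR,
\end{equation}
where $\gamma_j$ is a narrow cycle in $L_{z_1+ia_j}$, for some $z_1\in\Sigma$ with $\Im z_1=c$. In Proposition~\ref{prop:transport}, a trajectory which starts in $\wX_{m_0}$ cannot leave $\wX_m$ if $m>m_0+C\log m$. So any $z_1\in\Sigma$ of height $c$ can be used.

\subsubsection*{Places}
A \emph{place} is a pair $(z_0,d)$ with $d>0$. It comes with the coordinate $u=(z-z_0)/d$, to which the word ``standard'' refers. A strip is \emph{visible} if it contains a standard open set. A \emph{staircase} is a standard path made of finitely many horizontal and vertical segments. A property holds for \emph{almost every} staircase, or rectangle, if it holds whenever the coordinates of the vertices avoid some null subset of $\RR$. A \emph{branch} of a function given on a visible strip is an analytic continuation along a staircase starting in that strip, on a finite chain of standard discs.

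\begin{defi}
A function $F$ on a visible strip is \emph{split} at $(z_0,d)$ if, for every standard $R$, there is a holomorphic function $B$ on $\{|u|<R\}$ with the following property: along almost every staircase in this disc, $F$ has a branch and $F-B$ is constructible.
\end{defi}

This notion depends only on the scale of $d$ and on $z_0$ modulo $O(d)$. It is preserved by sums and by vertical translations of size $O(d)$. For $\ell>0$ we set
\[
\Delta_\ell f(z)=\frac{f(z+i\ell)-f(z-i\ell)}{2i}.
\]
Given a finite list $\ell_1,\dots,\ell_r$, we write
\[
q_d=\prod_{\ell_j\ll d}\Delta_{\ell_j},\qquad q_d^+=\prod_{\ell_j\lesssim d}\Delta_{\ell_j}.
\]

\begin{thm}\label{th:split}
There is a finite list of positive numbers $\ell_j=2\pi\lambda\cdot v_j$, with $v_j\in\ZZ^k$ standard, having the following property. Let $f$ be narrow at height $\Im z_0$ on a strip visible at $(z_0,d)$. Then:
\begin{enumerate}
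\item\label{split:1} $q_df$ is split at $(z_0,d)$;
\item\label{split:2} its branch at the end of almost any staircase extends to the visible strip containing that end, and is narrow at every height $\Im z_0+O(d)$, with the same $a_j$ as in \eqref{eq:narrow};
\item\label{split:3} for two such staircases with the same end, the difference of the branches has the form \eqref{eq:narrow} with short cycles, for every $z_1$ in a standard disc about that end.
\end{enumerate}
\end{thm}

The proof occupies the rest of this section.

\subsection{Moving short chains}
Fix a place $(z_0,d)$ and a narrow point $w_0$, and let $\cO_m\subset\wX$ be the ball of radius $m$ about $w_0$.

\begin{lemma}\label{lem:sard}
There are standard $C,\sigma_0>0$ such that, for all standard $m$ and $\sigma<\sigma_0$, the image of $\cO_m\cap\{\rho\leq\sigma d\}$ under $\Re t$ is covered by $C$ intervals of length $C\sigma d$.
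\end{lemma}

\begin{proof}
The subsets of $X$ defined by $\rho\leq\sigma d$ and $\max|\Re(w-w_0)_i|\leq m$ belong to a fixed semialgebraic family. It is thus enough to bound the variation of $t$ by $C\sigma d$ along a Nash arc of bounded degree in one of them. Let $\tau$ be the parameter of the arc. Unless $t$ is constant, the $P_i$ and $\rd t/\rd\tau$ are non-zero algebraic functions of $\tau$ of bounded degree. Let $S$ consist of $0$ and of their zeros, poles and branch points.

Subdivide the arc according to the nearest point of $\Re S$, and take this point as origin. Then $|\tau|\leq\dist(\tau,S)$, so $|\tau\,\rd w/\rd\tau|\leq C$ by Lemma~\ref{lem:monomial}, and $|\tau\,\rd t/\rd\tau|\leq C\sigma d$. This settles intervals of bounded logarithmic length.

Each of the remaining intervals lies deep in an annulus free of points of $S$. There, $\tau\,\rd t/\rd\tau$ is close to a monomial $\beta\tau^\mu$. If $\mu\neq0$, the variation of $t$ is at most $C\sigma d$. If $\mu=0$, integration around the annulus gives $\beta=\lambda\cdot v$, where $v\in\QQ^k$ is the vector of exponents of the $P_i$. This vector is non-zero and lies in a fixed finite set. Hence $\beta\ll d$ if $\sigma_0$ is small enough, and the interval has finite logarithmic length because $m$ is finite. The variation of $t$ is then $o(d)$.
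\end{proof}

\begin{lemma}\label{lem:move}
Let $\Xi$ be a short chain with $|u|\geq R$ on its boundary, where $u=(t-z_0)/d$. Consider a staircase in $\{|u|<R\}$ such that $u(\Xi)$ avoids a standard disc about its origin. For almost every such staircase, $\Xi$ can be deformed by a short homotopy, with fixed boundary, so that $u(\Xi)$ constantly avoids a standard disc about a point running along the staircase.
\end{lemma}

\begin{proof}
It suffices to treat one segment $S$ and the part of $\Xi$ lying in one ball $\cO_{m_0}$. We claim that there are a standard $m$ and a standard neighbourhood $U$ of $S$ such that $\rho\gtrsim d$ on $\cO_m$ above $U$, and such that gradient lifts of segments of $U$ parallel to $S$ stay in $\cO_m$ if they start in $\cO_{m_0}$.

Let $S$ be vertical. By Lemma~\ref{lem:sard}, the standard parts of the sets $\Re u(\cO_m\cap\{\rho\leq\sigma d\})$ form an increasing sequence of closed sets of measure at most $C^2\sigma$. Almost every abscissa avoids all of them for some standard $\sigma$. Lifts then have speed at most $1/\sigma$, a bound independent of $m$, and the claim follows.

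Let $S$ be horizontal. The set $E_m$ has $O(m^k)$ elements. By Lemma~\ref{lem:heights} and the Borel--Cantelli lemma, for almost every height there is a standard $c>0$ such that, for each $m$, we have $\rho\geq cm^{-k-2}d$ on $\cO_m$ above a standard neighbourhood of $S$. By Lemma~\ref{lem:sard}, a lift spends a time at most $C^2\sigma$ in $\cO_m\cap\{\rho\leq\sigma d\}$. Summing over dyadic values of $\sigma$, we see that its length inside $\cO_m$ is at most $C'\log m$, with $C'$ independent of $m$. The claim holds for $m$ large.

The homotopy is the flow of the gradient lift of the velocity of the running point, multiplied by a cut-off function of $u$ supported in a small standard disc about that point.
\end{proof}

\subsection{Adapted covers}
Let $Y\subset X$ be an irreducible subvariety of dimension $m$. Consider a connected finite \'etale cover $Z$ of a smooth dense open subset of $Y$, together with units $g_1,\dots,g_s$ which define a finite map from $Z$ to a torus and satisfy $g_i=P_i$ for $i\leq k$. Set $W=(\log g_i)$. We say that $Z$ is \emph{adapted} if every point $p$ is the centre of a holomorphic and algebraic chart, defined on a standard polydisc, in which
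\begin{itemize}
\item $|\rd W|$ is comparable to the Euclidean metric;
\item the norm $\varrho$ of $\rd t$ for the metric $|\rd W|$ satisfies $\varrho\asymp\varrho(p)$.
\end{itemize}
The metric is then complete, with finite curvature and injectivity radius $\gtrsim1$.

\begin{lemma}\label{lem:adapted}
Every $Y$ has an adapted cover, lying above any prescribed dense open subset.
\end{lemma}

\begin{proof}
We argue by induction on $m$, for an arbitrary irreducible variety, with finitely many non-zero rational functions in place of the $P_i$ and finitely many closed rational $1$-forms $\theta$ in place of $\rd t$. We are free to replace $Y$ with a finite \'etale cover of a dense open subset. We may thus assume that $Y$ is finite \'etale over
\[
\{(y,x)\in Y'\times\mathbb A^1\mid x\neq s_1(y),\dots,s_e(y)\},
\]
with $e\geq2$ distinct regular functions $s_j$ on $Y'$. We may also assume that the given functions are units, that each $\theta$ is regular, and that its coefficient $\theta_x$ on $\rd x$ is zero or a unit. Finally, we may assume that the points of the compactified generic fibre above
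\[
x=s_j,\qquad x=\infty,\qquad x=s_j+\tfrac{a}{e+2}(s_i-s_j)\quad(1\leq a\leq e+1)
\]
are rational. We call them \emph{sections}. If $\theta$ is regular along a section $\sigma$, it restricts to a closed form $\theta_\sigma$ on $Y'$. Apply the induction hypothesis to $Y'$, the functions $s_i-s_j$ and the forms $\theta_\sigma$, and let $Z'$ be the resulting cover. Let $Z$ be a component of $Y\times_{Y'}Z'$. As units we take the given functions, the units of $Z'$ and the $x-s_j$.

Let $p\in Z$, let $s_j$ be nearest to $x$ at $p$, and set $\eta=x-s_j$. By Lemma~\ref{lem:monomial}, units have finite logarithmic derivatives in algebraic charts. After shrinking the chart of $Z'$, each $s_i-s_j$ varies by less than a tenth of its value. The product of this chart with the disc $|\eta-\eta(p)|<|\eta(p)|/10$ then avoids the graphs of the $s_i$, so it lifts to $Z$. After shrinking once more, the first condition holds.

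If $\theta_x=0$, then $\theta$ is the pullback of a form $\theta_\sigma$ and the second condition holds. Otherwise, set $\kappa=|\eta\theta_x|(p)$, so that $|\eta\theta_x|\asymp\kappa$ on the chart. We claim that the integral of $\theta_x\rd x$ in the fibres, from a suitable section $\sigma$ to a point of a smaller chart, is a constant plus $O(\kappa)$. Its differential is $\theta-\theta_\sigma$. Cauchy's inequalities then give $|\theta|\asymp\kappa+|\theta_\sigma|$, and the second condition follows by induction.

Suppose first that $|s_i-s_j|\asymp|\eta|$ at $p$ for some $i$. One of the $e+1$ points $\frac a{e+2}(s_i-s_j)$ is at distance $\gtrsim|\eta(p)|$ from all the $s_l-s_j$. It can be joined to $\eta(p)$ by a path covered by finitely many charts, and the claim is clear.

Otherwise, $\eta(p)$ lies deep in an annulus free of the points $s_l-s_j$, and there $\eta\theta_x$ is close to a monomial $\beta(y)\eta^\mu$. Each end of the annulus is either a puncture or a region to which the first case applies, and at least one end is of the latter kind. If $\mu\neq0$, integrate radially towards the end where the monomial decreases. The integral is $O(\kappa)$, and $\theta$ is regular at this end if it is a puncture. If $\mu=0$, integrate to a fixed value $\eta_1$ near an end which is not a puncture. The integral is $\beta\log(\eta_1/\eta(p))+O(\kappa)$. Here $\beta$ is a rational multiple of a period of $\theta/2\pi i$, so it does not depend on $y$. This proves the claim.
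\end{proof}

\subsubsection*{Walls}
Fix an adapted cover $Z$ and $d>0$. The following construction is that of initial degenerations in tropical geometry. For each set $I$ of $m$ indices such that the $g_i$, $i\in I$, are algebraically independent, write $\rd t=\sum_{i\in I}h_i\,\rd W_i$. For each function $h$ among the $h_i/d$ and the $g_j$, $j\notin I$, choose a non-zero polynomial relation
\[
\sum c_{\alpha,e}\,g_I^\alpha\,h^e=0 .
\]
The \emph{weight} of a term is the affine function $\log|c_{\alpha,e}|+\alpha\cdot\Re W_I$ of $\Re W$, increased by $e\Re W_j$ if $h=g_j$. A \emph{wall} is a hyperplane on which two weights agree. We use for all $d$ the relations obtained by rescaling fixed relations for the $h_i$, so the directions of the walls do not depend on $d$.

For $v\in\ZZ^s$, let $\bar v\in\ZZ^k$ consist of its first $k$ coordinates. Let $\Phi^v_\vartheta$ be the flow on $Z$ of the orthogonal projection of the constant vector $iv$ onto the image of $\rd W$.

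\begin{lemma}\label{lem:circle}
There is a standard integer $M\geq1$ with the following property. Let $p\in Z$ satisfy $\varrho(p)\lesssim d$, and let $v\in M\ZZ^s$ be standard and parallel to all walls at finite distance from $\Re W(p)$. Then, from $p$ to $\Phi^v_\vartheta(p)$ with $\vartheta$ finite, $W$ increases by $i\vartheta v+o(1)$ and $t$ increases by $i\vartheta\lambda\cdot\bar v+o(d)$. Moreover, $\Phi^v_{2\pi}(p)$ is infinitely close to $p$.
\end{lemma}

\begin{proof}
Choose $I$ such that $\zeta=W_I-W_I(p)$ is a coordinate system, comparable to the chart, on a standard ball. For $h$ as above, let $h_0(\zeta)$ be the standard part of $h$, or of $h/h(p)$ if $h=g_j$. Divide the relation by the exponential of its largest weight at $p$ and take standard parts. The weights of the surviving terms have finite differences at $p$, so their linear parts agree on $v$. Hence, for generic $\zeta$, the function $\tau\mapsto h_0(\zeta+\tau v_I)$, multiplied by $e^{-\tau v_j}$ if $h=g_j$, takes its values among the roots of a fixed non-zero polynomial. It is therefore constant.

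Thus, up to infinitesimals, $v$ is tangent to $Z$, and both the tangent space and $\rd t/d$ are invariant along $\CC v$. This applies at every point of the trajectory, with the same $I$. It gives the assertion on $W$, and shows that $t$ increases by $c\vartheta+o(d)$ for some $c$.

Apply this to $v/M$. The points $\Phi^{v/M}_{2\pi j}(p)$, for standard $j$, are infinitely close to isolated points of the fibre of $g_I$ through $p$. There are at most $\deg g_I$ of those. Hence $\Phi^{v/M}_{2\pi j}(p)$ is infinitely close to $p$ for some $j$ with $1\leq j\leq\deg g_I$, and we can take $M=(\max_I\deg g_I)!$. Closing up the trajectory gives a loop on which $\rd t$ has period $2\pi i\lambda\cdot\bar v$. This determines $c$.
\end{proof}

\subsection{Shortening of chains}
By Lemma~\ref{lem:adapted} and Noetherian induction, $X$ has a finite decreasing filtration by closed subvarieties such that each successive difference is the image of an adapted cover. For each of these covers, consider the finitely many subspaces $\Lambda\subset\RR^s$ which are intersections of directions of walls, including $\RR^s$ itself. For each $\Lambda$ with non-zero image in $\RR^k$, choose $v\in\Lambda\cap M\ZZ^s$ with $\lambda\cdot\bar v>0$. The numbers $2\pi\lambda\cdot\bar v$ form our list $\ell_1,\dots,\ell_r$. The corresponding operator $\Delta_{\ell_j}$ acts on chains as $(\tau_{-\bar v}-\tau_{\bar v})/2i$.

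\begin{prop}\label{prop:shorten}
There is a standard $C$ such that the following holds at every place and for every standard $R$. Let $\Gamma$ be a narrow chain with $\Im u\leq1$ on $\Gamma$ and $|\Re u|\geq R+C$ on $\partial\Gamma$. Then
\[
q_d\Gamma=\Xi+\Theta+\partial\Psi,
\]
where $\Xi,\Theta,\Psi$ are narrow chains on which $\Im u\leq C$, the chain $\Xi$ is short, and $|u|\geq R$ on $\Theta$.
\end{prop}

\begin{proof}
We regard $\Gamma$ as a cycle modulo a set $S$ which is the union of finitely many balls of finite radius and of the \emph{deep region} $\{|\Re u|\geq R'\text{ or }\Im u\leq-R'\}$. Initially $R'=R+C$. We subdivide chains as finely as needed and discard the simplices lying in $S$. Each homotopy or operator below preserves narrowness and enlarges the balls by finite amounts. It decreases $R'$, and increases the upper bound for $\Im u$, by at most $1$. The number of these operations depends only on the filtration, and this determines $C$.

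Suppose that $\Gamma$ lies above a member $Y$ of the filtration. Let $Y'$ be the next member and $Z$ the adapted cover of $Y\smallsetminus Y'$. We show that, after applying the factors of $q_d$ attached to $Z$, the chain can be moved above $Y'$. Add to $S$, temporarily, a thin neighbourhood of the preimage of $Y'$. Lift the rest of $\Gamma$ to $Z\times_X\wX$, by taking its full preimage divided by the degree. The homotopies are constructed there and then pushed down.

\emph{Step 1.} Apply, for a time $R+2C$, the gradient lift in $Z$ of the downward unit vector of the $u$-plane, cut off smoothly between $\varrho=Kd$ and $\varrho=2Kd$. For $K$ standard and large, trajectories have length at most $1$, so $\varrho$ changes along them by a finite factor. The points where $\varrho/d$ is large enough end up in the deep region. We may thus assume that $\varrho\lesssim d$ on $\Gamma$.

\emph{Step 2.} For standard $A$, let $\Lambda_A(p)$ be the intersection of the directions of the walls within distance $A$ of $\Re W(p)$. It decreases with $A$. Suppose that $\dim\Lambda_A\leq j$ on $\Gamma$, which holds for $j=s$. We lower $j$ by one.

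By saturation, given a standard time and a standard error, the conclusions of Lemma~\ref{lem:circle} hold within that error at all $p\in\Gamma$ with $v\in\Lambda_A(p)$, provided that $A$ is large enough. Increase $A$ accordingly. For $\dim\Lambda=j$, let $\Gamma_\Lambda$ consist of the simplices which meet $\{\Lambda_{A+1}=\Lambda\}$. On $\Gamma_\Lambda$ we have $\Lambda_A=\Lambda$, so these parts are disjoint. Their boundaries, and the rest of $\Gamma$, lie in $S\cup\{\dim\Lambda_{A+1}<j\}$. There are three cases.
\begin{itemize}
\item The image of $\Lambda$ in $\RR^k$ is zero. Each $\Re w_i$ is then, up to a constant, a linear combination of equations of nearby walls. So $\Gamma_\Lambda$ is short, and we add it to $S$.
\item The vector $v$ chosen in $\Lambda$ satisfies $\lambda\cdot\bar v\gtrsim d$. The flow $\Phi^v$ carries $\Gamma_\Lambda$ down into the deep region in a finite negative time.
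\item We have $\lambda\cdot\bar v\ll d$. The flow $\Phi^v$ for $|\vartheta|\leq2\pi$, completed by short geodesics, is a homotopy from $\tau_{-\bar v}$ to $\tau_{\bar v}$ along which $u$ varies by less than $1$. We apply $(\tau_{-\bar v}-\tau_{\bar v})/2i$ to $\Gamma$. The image of $\Gamma_\Lambda$ is homologous to a multiple of the chain swept by $\partial\Gamma_\Lambda$.
\end{itemize}
In the last two cases $\Re W$ varies by less than $1$. The chain swept by $\partial\Gamma_\Lambda$ thus lies in the enlarged set $S$ or in $\{\dim\Lambda_{A+2}<j\}$, as required. When $j=0$, the first case applies to all of $\Gamma$.

\emph{Step 3.} All displacements so far are bounded, in the complete metric of $Z$, independently of the thin neighbourhood. If the latter was chosen thin enough, what remains of $\Gamma$ is therefore as close as we wish to a fixed compact part of the preimage of $Y'$. An arbitrarily small homotopy retracts it into this preimage. This completes the induction.
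\end{proof}

\begin{proof}[Proof of Theorem \ref{th:split}]
By linearity and translation, we may assume that $f=I_\gamma$. Fix a large standard $R$. The function $t$ has only countably many critical values on the union of the $\wX_m$, $m$ standard. After an infinitesimal change of height, none of them lies on the horizontal line through $z_0$. By Proposition~\ref{prop:transport}, $\gamma$ sweeps a narrow $n$-chain $\Gamma$ above the segment $[-R-C,R+C]$ of the $u$-plane. Set
\[
\cC_\Gamma(z)=\frac1{2\pi i}\int_\Gamma\frac{\Omega}{t-z},
\]
and let $\cC_\pm$ be the restrictions of this function to the upper and lower half-planes. By the Plemelj formula, both extend to $\Sigma\cap\{|\Re u|<R\}$, where $f=\cC_+-\cC_-$.

The integrand is closed, so Proposition~\ref{prop:shorten} gives $q_d\cC_+=\cC_{\Xi_+}+\cC_{\Theta_+}$ for $\Im u>C$. The second term is holomorphic for $|u|<R$. On a ball of finite radius, $\wX$, $t$ and $\Omega$ are subanalytic. By triangulation we may thus assume that $\Xi_+$, whose boundary lies in $\{|u|\geq R\}$, is a finite combination of subanalytic simplices. Lemma~\ref{lem:move} continues $\cC_{\Xi_+}$ along almost every staircase. Near each point of the staircase, the deformed chain is homologous, away from a standard disc and with fixed boundary, to a subanalytic one. The continuation is therefore constructible.

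The same applies to $\cC_-$, with upper and lower exchanged. Bringing both continuations to a common point of $\Sigma$ inside this strip, and subtracting, we obtain \eqref{split:1}.

Each branch of $q_df$ is now locally of the form $\cC_{\Xi+\Theta}$, where $\Xi+\Theta$ is the boundary of a narrow chain $\Psi$, because the two copies of $q_d\Gamma$ cancel. For $z$ in a strip, the residue formula identifies it with the integral of $\Omega/\rd t$ over the narrow cycle $\Psi\cap L_z$. Prolonging the staircase vertically, we get \eqref{split:2}. For two branches, the chains $\Xi$ differ by the boundary of a short chain, whence \eqref{split:3}.
\end{proof}

\section{Doubling estimates}\label{sec:doubling}

\subsection{Statement}
A holomorphic function $F$ on a standard connected open set, or on a chain of standard discs, is \emph{doubling} if it is zero or if, for some $\sigma>0$, the function $F/\sigma$ is finite on standard compact sets and has a non-zero standard part. The suprema of $|F|$ on any two standard compact segments or discs are then comparable. Definable holomorphic functions are doubling (Lemma~\ref{lem:cartwright}).

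A split function is \emph{tame} if its branch along almost every staircase is doubling. Tameness passes from a function to its branches on other visible strips, and conversely. If a tame function extends holomorphically to a standard domain, it is doubling there, by the maximum principle on small rectangles.

\begin{thm}\label{th:tame}
For every large enough standard $\nu$, the following holds at all places. Let $f$ be narrow at height $\Im z_0$ on a strip $\Sigma$ visible at $(z_0,d)$.
\begin{enumerate}
\item[$(\mathrm T_d)$] The function $q_d^\nu f$ is tame at $(z_0,d)$.
\item[$(\mathrm T_d^+)$] If $\Sigma$ has width $\gg d$, then $(q_d^+)^\nu f$ is tame at $(z_0,d)$.
\end{enumerate}
\end{thm}

By Theorem~\ref{th:split}\eqref{split:2}, $q_df$ and $q_d^+f$ are again narrow at height $\Im z_0$. So if one of these statements holds with some exponent, it holds with all larger ones.

\subsection{Two maximum principles}
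For $\ell\asymp1$ and an integer $j$, the kernel
\[
\cK(z)=\frac\pi\ell\,\frac{e^{j\pi z/\ell}}{e^{\pi z/\ell}-1}
\]
has period $2i\ell$ and residue $1$ at $0$. Let $\varphi$ be holomorphic near $[a,b]\times[-\ell,\ell]$ and let $a+1\leq x\leq b-1$. The residue theorem gives
\begin{equation}\label{eq:kernel}
\varphi(x)=\frac1{2\pi i}\biggl(\int_{a-i\ell}^{a+i\ell}-\int_{b-i\ell}^{b+i\ell}\biggr)\cK(x-\zeta)\varphi(\zeta)\,\rd\zeta+\frac1\pi\int_a^b\cK(x-y-i\ell)\,\Delta_\ell\varphi(y)\,\rd y.
\end{equation}
In the next two lemmas, $p=\Delta_{l_1}\cdots\Delta_{l_e}$ with all $l_i\asymp1$, and $h=\sum l_i$.

\begin{lemma}\label{lem:local}
Let $F$ be split at $(0,1)$ and let $\sigma>0$. For almost every rectangle $\cR=[a,b]\times[-c,c]$, either of the following conditions implies that any branch of $F$ along almost any staircase inside $\cR$ is doubling or is $O(\sigma)$.
\begin{enumerate}
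\item[(a)] The boundary of $\cR$ is a finite union of segments on each of which some branch of $F$ is $O(\sigma)$.
\item[(b)] Near each of the sets $[a,a+1]\times[-c-h,c+h]$ and $[b-1,b]\times[-c-h,c+h]$, some branch of $F$ is holomorphic and $O(\sigma)$. On each horizontal side of $\cR$, some branch of $pF$ is $O(\sigma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $B$ on a disc containing everything involved. Call a function on a segment \emph{controlled} if it is constructible up to $O(\sigma)$. In case (a), $B$ is controlled on $\partial\cR$.

In case (b), set $B_i=\Delta_{l_1}\cdots\Delta_{l_i}B$. Then $B_e=pB$ is controlled on the horizontal sides. If $B_i$ is controlled there, so is $B_{i-1}$: near the ends by assumption, and elsewhere by \eqref{eq:kernel} with $j=0$, since constructible functions are stable under integration. So $B$ is again controlled on $\partial\cR$.

By Cauchy's formula, $B=T+O(\sigma)$ inside $\cR$, with $T$ holomorphic and constructible. Along the staircase we thus have $F=(F-B+T)+O(\sigma)$, and the first term is doubling. If its size is $\gg\sigma$, then $F$ is doubling. Otherwise $F=O(\sigma)$.
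\end{proof}

Let now $F\neq0$ be holomorphic near $[\alpha-2,\beta+2]\times[-2h,2h]$, where $\beta-\alpha$ may be infinite. Set
\[
m(x)=\sup\{|F(z)|\mid|\Re z-x|\leq1,\ |\Im z|\leq h\}.
\]
A \emph{surge} is a pair $a<b$ in $[\alpha,\beta]$ with $b-a$ finite and $m(b)\gg m(a)$.

\begin{lemma}\label{lem:long}
Assume that, for a standard $C$ and all $x\in[\alpha,\beta]$, the function $G=pF$ satisfies
\begin{equation}\label{eq:G}
\sup\{|G(z)|\mid|\Re z-x|\leq2,\ |\Im z|\leq h\}\leq C\sup_{[x-1,x+1]}|G|.
\end{equation}
Then there is a standard $C'$ such that, for arbitrarily large standard $K$ and all $a\leq x\leq b$ in $[\alpha,\beta]$,
\begin{equation}\label{eq:weighted}
m(x)e^{-Kx}\leq C'e^{2K}\bigl(m(a)e^{-Ka}+m(b)e^{-Kb}\bigr).
\end{equation}
If $F$ has a surge, it has one of the form $(a,\beta)$.
\end{lemma}

\begin{proof}
By \eqref{eq:G}, $G$ is $O(m(x))$ on the box defining $m(x)$. Solving $pF=G$ for its extreme terms shows that $F=O(m(x))$ for $|\Re z-x|\leq1$ and $|\Im z|\leq2h$. Iterating \eqref{eq:G} gives $|G(z)|\lesssim m(a)e^{K_0(\Re z-a)}$ on $[a,b]\times[-h,h]$, with $K_0$ standard.

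There are a standard $\kappa>0$ and arbitrarily large $K\geq K_0$ at distance at least $\kappa$ from all the sets $(\pi/l_i)\ZZ$. Take $\ell=l_i$ and $j$ with $(j-1)\pi/\ell<K<j\pi/\ell$. At the points which occur in \eqref{eq:kernel} we have $|\cK(z)|\lesssim e^{K\Re z-\kappa|\Re z|}$, uniformly in $K$. Let $M$ be the sum in parentheses in \eqref{eq:weighted}. By descending induction on $i$,
\[
|\Delta_{l_1}\cdots\Delta_{l_i}F(z)|\,e^{-K\Re z}\lesssim e^KM\quad\text{on }[a,b]\times[-h,h],
\]
uniformly in $K$. Indeed, this is clear within distance $1$ of the ends, and elsewhere it follows from \eqref{eq:kernel} on each horizontal line. The case $i=0$ gives \eqref{eq:weighted}.

Let $(a,b)$ be a surge. Applying \eqref{eq:weighted} to $a\leq b\leq\beta$ gives $m(\beta)e^{-K\beta}\gg m(a)e^{-Ka}$. If $\beta-a\leq3$, then $(a,\beta)$ is a surge. Otherwise, taking $x=\beta-3$ gives $m(\beta-3)\leq2C'e^{-K}m(\beta)$ for arbitrarily large $K$.
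\end{proof}

\subsection{Crossing an annulus}
Given $z_0$ and $f$ as in \eqref{eq:narrow}, call a scale \emph{singular} if it meets the $\RR$-span of the $\lambda_i$ and of the sets $V-\Re z_0$ and $E-a_j-\Im z_0$. There are finitely many singular scales.

\begin{prop}\label{prop:annulus}
Let $d\ll d'$, with no singular scale strictly in between. Let $f$ be narrow at height $\Im z_0$ on the strip containing $z_0+r$ for $d\ll r\ll d'$, and set $F=q_{d'}f=q_d^+f$.
\begin{enumerate}
\item\label{ann:1} For some standard $A$, the function $F$ extends holomorphically to the sector $Ad\leq|z-z_0|\leq d'/A$, $|\arg(z-z_0)|\leq3\pi$.
\item\label{ann:2} If $F$ is tame at $(z_0,d')$, it is tame at $(z_0,d)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $d\ll r\ll d'$ and work at the place $(z_0,r)$, where $F=q_rf$. Standard compact subsets of $\{\Re u>0\}$ lie in one strip, and so do those of $\{\Re u<0\}$. A non-zero standard height is at distance $\gtrsim r$ from all the sets $E_m-a_j$, $m$ standard. By Lemma~\ref{lem:heights}, narrow cycles near such a height can be carried across the imaginary axis by gradient lifts of finite speed. By Theorem~\ref{th:split}\eqref{split:2}, $F$ therefore extends across each imaginary half-axis, and so do the resulting branches. Saturation gives \eqref{ann:1}.

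Use on the sector the coordinate $\log(z-z_0)$. The function $G=\Delta_\pi F$ is a multiple of the difference of two branches of a split function. It is thus constructible along almost every staircase at $(z_0,r)$, hence doubling. By saturation, \eqref{eq:G} holds throughout the sector, after increasing $A$.

If $F\neq0$ is tame at $(z_0,d')$, there is no surge at the outer end. By Lemma~\ref{lem:long}, there is none at all. Now work at $(z_0,d)$, where $F$ is split. Let $\sigma=m(x)$, for a point $x$ at finite distance from the inner end. The absence of surges shows that condition (a) of Lemma~\ref{lem:local} holds for all large squares. Given a staircase, prolong it so that it also runs around a small rectangle of the sector containing a point where $|F|=\sigma$. Along the prolonged staircase, $F$ is doubling or $O(\sigma)$. In the second case it is doubling as well, since $|F|$ reaches $\sigma$.
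\end{proof}

\subsection{Following a horizontal line}

\begin{prop}\label{prop:line}
Assume that $d\asymp\ell_j$ for some $j$. If $(\mathrm T_d^+)$ holds with exponent $\nu\geq1$, then $(\mathrm T_d)$ holds with exponent $\nu+1$.
\end{prop}

\begin{proof}
Rescale so that $d=1$. The function $f_1=q_df$ is narrow at every height at finite distance from $\Im z_0$. Choose such a height which is not infinitely close to any of the countably many points of the sets $E_m-a_j$, and take it as height zero. By Proposition~\ref{prop:transport}, the cycles defining $f_1$ can be carried along the whole real line inside a fixed $\wX_m$. By Lemma~\ref{lem:heights}, we have $\rho\gtrsim1$ near them. So $f_1$ extends to a band of standard width about the line and to all the strips, and it is narrow at height zero on each strip.

Set $F=q_d^\nu f_1$, which we assume non-zero, and write $(q_d^+)^\nu=p\,q_d^\nu$ and $G=pF$. The function $F$ is split at every place $(x,1)$ with $x$ real. Call a strip \emph{wide} if its width is infinite. By $(\mathrm T_d^+)$, the restriction of $G$ to a wide strip is tame at each such place where this strip is visible. Hence, by saturation, Lemma~\ref{lem:long} applies in each wide strip, at distance at least $3$ from $V$. For such a point $x$, the equation $pF=G$ also shows that $F=O(m(x))$ at all finite heights above $[x-1,x+1]$.

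Let $a<b$ be two such points at finite distance, possibly in different wide strips. Lemma~\ref{lem:local}(b) gives:
\begin{itemize}
\item[$(*)$] along almost every staircase in $\{a\leq\Re z\leq b\}$, any branch of $F$ is doubling or is $O(m(a)+m(b))$.
\end{itemize}

We claim that there is no surge in a wide strip. Otherwise, take the rightmost wide strip containing one. If it is unbounded on the right, \eqref{eq:weighted} shows that $m(x)$ grows exponentially as $x\to+\infty$, contrary to Lemma~\ref{lem:growth}. If not, Lemma~\ref{lem:long} gives a surge $(a,b)$ at its right end. Choose $b_1$ in the next wide strip, at finite distance from $b$, and set $b_2=b_1+5$. Then $m(b_2)\lesssim m(b_1)$.

Consider a staircase which starts in the box about $a$, follows the band, and runs around points of the boxes about $b$ and $b_1$ where $|F|$ equals $m(b)$ and $m(b_1)$. Since $m(b)\gg m(a)$, the function $F$ is not doubling along it. By $(*)$, it is $O(\sigma)$ there, with $\sigma=m(a)+m(b_2)$. But $|F|$ reaches $\max(m(b),m(b_1))\gtrsim\sigma$, so $F$ is doubling after all. This contradiction proves the claim.

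The same argument applies with left and right exchanged. So $m(x)\asymp m(x')$ for any two points at finite distance in a wide strip. At the given place, let $\sigma$ be the sum of the values of $m$ at a point of the leftmost and at a point of the rightmost visible strip. Then $(*)$ holds on arbitrarily large standard rectangles with the bound $O(\sigma)$. Prolonging a given staircase around a point where $|F|\gtrsim\sigma$, we see that $F$ is doubling along it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:tame}]
If $e\gg|\lambda|$, then $(\mathrm T_e)$ holds with exponent $1$. Indeed, $\Im t=O(|\lambda|)$ on narrow chains, whereas $q_eI_\gamma$ is represented by narrow cycles at heights differing by $e$. Hence $q_eI_\gamma=0$.

We now descend through the scales of the $\ell_j$. Given $d$, let $e$ be the smallest $\ell_j\gg d$, or any number $\gg d+|\lambda|$ if there is none. Set $q=q_e=q_d^+$, and assume $(\mathrm T_e)$ with exponent $\nu$.

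To prove $(\mathrm T_d^+)$, we may assume by symmetry that $\Sigma$ extends to a distance $r\gg d$ to the right of $z_0$, possibly $r=\infty$. Let $j$ be the number of points of $V$ to the right of $\Sigma$. We show by induction on $j$, for all $d\ll e$ with $q_d^+=q$ at once, that $q^{\nu+j}f$ is tame at $(z_0,d)$.

If $r\gtrsim e$, this function is tame at $(z_0,e)$. If $r\ll e$, continue $qf=q_rf$ to the rightmost strip visible at $(z_0,r)$. The continuation is narrow at height $\Im z_0$, and the induction hypothesis applies to it with $r$ in place of $d$. So $q^{\nu+j}f$ is tame at $(z_0,r)$. In both cases, finitely many applications of Proposition~\ref{prop:annulus} bring us down to $(z_0,d)$. Thus $(\mathrm T_d^+)$ holds with exponent $\nu+\#V$.

If $d\asymp\ell_j$ for some $j$, Proposition~\ref{prop:line} gives $(\mathrm T_d)$. Otherwise $q_d=q_d^+$, and we apply $(\mathrm T_d^+)$ to a continuation of $q_df$ to the rightmost visible strip. Either way, $(\mathrm T_d)$ holds with exponent $\nu+\#V+1$. Since the list of the $\ell_j$ is finite, the exponents are bounded independently of $d$.
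\end{proof}

\section{Counting the real zeros}\label{sec:count}

If Theorem~\ref{th:main} were false, the ultraproduct of the functions of Lemma~\ref{lem:reduction} would contradict the following proposition.

\begin{prop}\label{prop:finite}
Let $f$ be narrow at height zero on a strip $\Sigma$ and real on $\Sigma\cap{}^*\RR$. Then $f$ has finitely many isolated zeros in any interval $[a,b]\subset\Sigma$.
\end{prop}

After cutting the interval in two, a translation and possibly a reflection, we may assume that $0$ is the left end of $\Sigma$ and that $\dist(x,V)=x$ on $[a,b]$. We take $z_0=0$, and $\nu$ as in Theorem~\ref{th:tame}.

\begin{lemma}\label{lem:rolle}
Let $q$ be $q_a$ or $q_a^+$. If $q^{\nu+1}f$ has finitely many isolated zeros in $[a,b]$, then so has $f$.
\end{lemma}

\begin{proof}
Apply the factors of $q^{\nu+1}$ in the order of increasing steps. The function to which a factor $\Delta_\ell$ is applied has the form $q_\ell^\nu(p\,q_\ell f)$, where the steps of $p$ are $\asymp\ell$. The function $p\,q_\ell f$ is narrow at height zero, by Theorem~\ref{th:split}\eqref{split:2}. By $(\mathrm T_\ell)$, the function $q_\ell^\nu(p\,q_\ell f)$ is tame at $(a,\ell)$ and at $(b,\ell)$. Lemma~\ref{lem:petrov} therefore applies at each step.
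\end{proof}

Let $d\ll d'$ be consecutive among the singular scales and those of $a$ and $b$, with $a\lesssim d$ and $d'\lesssim b$. By Proposition~\ref{prop:annulus}\eqref{ann:1}, $F=q_{d'}^{\nu+1}f$ extends to a sector. Set
\[
G(x)=F(xe^{i\pi})-F(xe^{-i\pi}).
\]

\begin{lemma}\label{lem:variation}
For $A$ standard and large, $G$ is definable on the complement in $[Ad,d'/A]$ of finitely many intervals, each contained in an interval of the form $[x,2x]$.
\end{lemma}

\begin{proof}
We have $G(x)=G_1(-x)$, where $G_1$ is holomorphic on the strip $\Sigma'$ containing $-r$ for $d\ll r\ll d'$. For standard $m$, let $D_m$ be the set of $x\in[Ad,d'/A]$ such that $G_1$ is a linear combination of functions $I_\gamma(z+ia_j)$, where each $\gamma\subset L_{-x+ia_j}$ lies in a ball of radius $m$ with centre $w_0\in\wX_m$.

After translation by $-w_0$, the intersection of this fibre with this ball belongs to a fixed subanalytic family. Its parameters $e^{w_0}$ and $-x+ia_j-t(w_0)$ are definable functions of $(x,j,w_0)$. By subanalytic triviality, the set of these triples splits into finitely many definable cells, over each of which the homology is generated by finitely many continuous families of subanalytic cycles. Each family determines a single function $I_\gamma$ on $\Sigma'$. By stability under integration, $x\mapsto I_\gamma(-x+ia_j)$ is definable on the projection of the cell. It follows that $D_m$ is a Boolean combination of these projections, and that $G$ is definable on $D_m$.

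By Theorem~\ref{th:split}\eqref{split:3}, for $d\ll r\ll d'$ the interval $[r,2r]$ meets some $D_m$. By saturation, after increasing $A$, a single $D_m$ meets all the intervals $[r,2r]\subset[Ad,d'/A]$. Its complement is definable, so it has the required form.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:finite}]
If $b\asymp a$, then $q_a^{\nu+1}f$ is doubling near $[a,b]$ by $(\mathrm T_a)$. It has finitely many isolated zeros there, and Lemma~\ref{lem:rolle} applies.

Subdividing, we are left with the case where $a\ll b$ and $[a,b]$ lies in $[2Ad,d'/2A]$, outside the exceptional intervals of Lemma~\ref{lem:variation}. Then $F=(q_a^+)^{\nu+1}f=q_b^{\nu+1}f$ is tame at $(0,a)$ and at $(0,b)$, by Theorem~\ref{th:tame}. The definable function $G$ has finitely many isolated zeros in $[a,b]$. By Lemma~\ref{lem:petrov}, applied in the coordinate $\log z$ with $\ell=\pi$, so has $F$. We conclude by Lemma~\ref{lem:rolle}.
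\end{proof}

This completes the proof of Theorem~\ref{th:main}.

\appendix
\section{Tame geometry and function theory}

\subsection{Definable functions}
Subanalytic sets and definable sets form o-minimal structures. We use cell decomposition, definable choice, triangulation, definable triviality and uniform finiteness in families; see \cite{vdD,DM}. A function is \emph{constructible} if its real and imaginary parts are polynomials in subanalytic functions and in logarithms of positive subanalytic functions. Constructible functions are definable. If $f(x,y)$ is constructible, there is a constructible function of $x$ which equals $\int f(x,y)\,\rd y$ wherever this integral converges absolutely \cite{CLR,CM}.

\begin{lemma}\label{lem:PB}
Let $g$ be a positive function of one variable in a fixed subanalytic family. There are a constant $C$, depending only on the family, and a set $E$ with at most $C$ elements, such that $|g'/g|\leq C/\dist(\cdot,E)$.
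\end{lemma}

\begin{proof}
By the preparation theorem \cite{LR}, the domain splits into boundedly many intervals on each of which $g$ is within a bounded factor of a function $a|y-\theta|^\mu$, with $\theta$ outside the interval and $\mu$ in a fixed finite set. We may also assume that $g'$ is monotone and of constant sign. Let $E$ be the set of endpoints and $\delta=\dist(y,E)/2$. Then $\delta|g'(y)|$ is at most the oscillation of $g$ on $[y-\delta,y+\delta]$, which is at most $Cg(y)$.
\end{proof}

\subsection{Multivalent functions}
Let $g=\sum a_jz^j$ be holomorphic in the unit disc and take each value at most $p$ times. Cartwright's theorem states that
\[
|g(z)|\leq C(p)(1-|z|)^{-2p}\max_{j\leq p}|a_j|.
\]
If $g$ has no zero, then $|a_1|\leq4p|a_0|$. Both results can be found in \cite[Chap.~2 and 5]{Hay}.

\begin{lemma}\label{lem:cartwright}
A definable holomorphic function on a standard disc is doubling.
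\end{lemma}

\begin{proof}
If the function is not constant, its fibres are discrete and definable. Their cardinality is thus bounded by a standard $p$, and Cartwright's theorem applies.
\end{proof}

The next statement is a form of the monomialization lemma of \cite{BN}.

\begin{lemma}\label{lem:monomial}
Let $g$ be an algebraic function of bounded degree. If a branch of $g$ is holomorphic and has no zero on a disc of radius $\delta$, then $|g'/g|\leq C/\delta$ at the centre. If $g$ has no zero, pole or branch point in $a<|y|<b$, then for $Ca<|y|<b/C$ each branch satisfies
\[
g(y)=\beta y^\mu(1+\epsilon(y)),\qquad|\epsilon(y)|\leq C\bigl((a/|y|)^{1/C}+(|y|/b)^{1/C}\bigr),
\]
where the Laurent--Puiseux series $\epsilon$ has no constant term. The constant $C$ and the height of the rational number $\mu$ are bounded in terms of the degree.
\end{lemma}

\begin{proof}
The first assertion is the inequality $|a_1|\leq4p|a_0|$. It shows that $yg'/g$ is bounded for $2a<|y|<b/2$. On a cover of bounded degree $e$ of this annulus, $g$ is single-valued. The constant term $\mu$ of the Laurent series of $yg'/g$ lies in $\frac1e\ZZ$, and Cauchy's inequalities bound the other terms. It remains to integrate and to normalize $\beta$.
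\end{proof}

\subsection{Petrov's argument}

\begin{lemma}\label{lem:petrov}
Let $f$ be holomorphic near $[a,b]\times[-\ell,\ell]$ and real on $[a,b]$. Assume that $f$ is doubling on standard neighbourhoods of the vertical sides, at the places $(a,\ell)$ and $(b,\ell)$. If $\Delta_\ell f$ has finitely many isolated zeros in $[a,b]$, then so has $f$.
\end{lemma}

\begin{proof}
We may assume that $f\neq0$. The number of zeros inside the rectangle is at most $\frac1{2\pi}\int\rd\arg f$, the integral being taken over the boundary with the zeros of $f$ removed.

Near a vertical side, $f$ is the product of a polynomial of standard degree and of a unit with finite logarithmic derivative in the coordinate of the place. So these sides contribute finite amounts. On the horizontal sides, $\Im f=\pm\Delta_\ell f$. If this function vanishes identically, then $\rd\arg f=0$ there. Otherwise, $\arg f$ changes by at most $\pi$ between two of its consecutive zeros.
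\end{proof}

\end{document}
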